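\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cM}{\mathcal{M}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\divop}{div}

\begin{document}
\title{\bf Conformally invariant Neumann problems and geodesic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{abstract}
We show that critical points of a two-dimensional conformally invariant Lagrangian can be discontinuous at every point of a free boundary, although the data are analytic and the boundary condition is elliptic. The obstruction is a pseudo-Riemannian metric on the support manifold. The basic decay estimate with $L^1$ data holds if and only if its geodesic flow preserves a norm. Boundary regularity holds stably under uniform perturbations if and only if the metric is definite.
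\end{abstract}
{\small\bf MSC 2020. 35J57, 35B65, 58E20, 53C50}

\section{Introduction}
Wente's inequality \cite{Wente,BrCo} states that the solution of $-\Delta\varphi=\nabla a\cdot\nabla^\perp b$ with zero Dirichlet data is bounded and has finite energy whenever $\nabla a,\nabla b\in L^2$. It underlies H\'elein's theorem on harmonic maps \cite{Hel} and Rivi\`ere's proof of Hildebrandt's conjecture \cite{Riv}. Da Lio and Palmurella \cite{DLP} and Hirsch \cite{Hir} showed that the inequality fails for the Neumann problem. By \cite{DLP}, boundedness is lost even under the natural condition $\partial_\nu\varphi=-a\,\partial_\tau b$.

We determine here what remains of the nonlinear theory when the Jacobian enters the boundary condition in this way.

Let $(N,g)$ be a closed Riemannian manifold, isometrically embedded in $\R^n$. Let $K\subset N$ be a closed connected submanifold of positive dimension, possibly $N$ itself, and let $\omega$ be a $2$-form on $N$. All these data are smooth. We write $z=x_1+ix_2$, $D_r^+=\{|z|<r,\ x_2>0\}$, $D^+=D_1^+$ and $I=(-1,1)$. A map $u\in W^{1,2}(D^+,N)$ is \emph{admissible} if its trace on $I$ lies in $K$. On such maps we consider the conformally invariant Lagrangian (see \cite{Gru}):
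\[
\mathcal L(u)=\int_{D^+}\frac12|\nabla u|^2+\omega(u)(\partial_1u,\partial_2u)\,dz .
\]
Define $H$ on $N$ by $g(H(v,w),X)=d\omega(X,v,w)$. On $TK$, define a skew endomorphism $B$ and a symmetric form $h$ by:
\[
g(Bv,w)=\omega(v,w),\qquad h(v,w)=g(v,w)-g(Bv,Bw).
\]
With $\partial_\nu=-\partial_2$ and $\partial_\tau=\partial_1$, the inhomogeneous Euler--Lagrange system is:
\begin{equation}\label{NP}
\left\{\begin{array}{rl}
-(\Delta u)^{TN}+H(u)(\partial_1u,\partial_2u)=f&\quad\mbox{in }D^+,\\[2mm]
(\partial_\nu u)^{TK}-B(u)\,\partial_\tau u=f_0&\quad\mbox{on }I,
\end{array}\right.
\end{equation}
where superscripts denote orthogonal projections, and $f\in T_uN$, $f_0\in T_uK$ are integrable. An admissible map is a \emph{weak solution} if $\delta\mathcal L(u)[V]=\int_{D^+}f\cdot V+\int_If_0\cdot V$ for all bounded $W^{1,2}$ sections $V$ of $u^*TN$ that are tangent to $K$ on $I$ and vanish near $|z|=1$. We set
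\[
\cE(u)=\|f\|_{L^1(D^+)}+\|f_0\|_{L^1(I)},
\]
and call $u$ a \emph{critical point} if $\cE(u)=0$. The tangential boundary symbol of \eqref{NP} is $1\pm iB$. Thus the problem is elliptic in the sense of Lopatinskii and Shapiro exactly when $h$ is non-degenerate, and \emph{we assume this throughout}.

Critical points are smooth in $D^+$ by \cite{Riv}. If $B=0$, they are H\"older continuous up to $I$ by a theorem of Schikorra \cite{Sch}; see also \cite{GHN,Sche}. For $B\neq0$, M\"uller \cite{Mul} proved the regularity of stationary $H$-surfaces in $\R^3$ that are assumed to be continuous, and Gao and Zhu \cite{GZ} developed a min-max existence theory in the range $\|B\|<1$.

Our first result shows that Hildebrandt's conjecture does not extend to all elliptic free boundaries.

\begin{Th}\label{Neg}
Let $N=K=\R^3/(2\pi\mathbb Z)^3$ and $\omega(y)(v,w)=b(y)\cdot(v\times w)$, where
\[
b(y)=\big(3\cos y_2+3\sin y_3,\ -3\sin y_2\cos y_3,\ 3\cos y_2\sin y_3-1\big).
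\]
The Euler--Lagrange system of $\mathcal L$ is the elliptic problem:
\[
\left\{\begin{array}{ll}
\Delta u=0&\quad\mbox{in }D^+,\\
\partial_\nu u=b(u)\times\partial_\tau u&\quad\mbox{on }I.
\end{array}\right.
\]
It has a weakly conformal $W^{1,2}$ solution that is discontinuous at every point of $I$.
\end{Th}

We say that the geodesic flow of $h$ \emph{preserves a norm} if there is a continuous function $F\colon TK\to[0,\infty)$ which is a norm on each tangent space and for which $F(\gamma')$ is constant along every $h$-geodesic $\gamma$. The next two theorems are our main result.

\begin{Th}\label{main}
Suppose that the geodesic flow of $h$ preserves a norm. Then there are $\varepsilon_0,C>0$ such that every weak solution of \eqref{NP} with $\|\nabla u\|_{L^2}+\cE(u)\le\varepsilon_0$ satisfies:
\begin{equation}\label{est}
\frac1r\int_{D_r^+}|\nabla u|\le C\Big(r^{1/2}\|\nabla u\|_{L^2(D^+)}+\cE(u)\Big),\qquad 0<r<1.
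\end{equation}
Moreover every critical point of $\mathcal L$ is smooth in $D^+\cup I$.
\end{Th}

\begin{Th}\label{conv}
Conversely, suppose that for some $\varepsilon_0,C>0$ the estimate \eqref{est} holds for all smooth admissible maps with $\|\nabla u\|_{L^2}+\cE(u)\le\varepsilon_0$. Then the geodesic flow of $h$ preserves a norm.
\end{Th}

If $h$ is definite one can take $F(v)=|h(v,v)|^{1/2}$. This includes the case $\|B\|<1$, and every elliptic problem with $\dim K=2$.

In the indefinite case the eigenvalues of $B$ do not decide regularity. Indeed, replace $b$ by $|b|e_1$ in Theorem \ref{Neg}. This changes neither the interior equation nor the eigenvalues of $B$ at any point. But $e_1$ is now a Killing field of $h$ with $h(e_1,e_1)=1$, so $(2h(v,e_1)^2-h(v,v))^{1/2}$ is a preserved norm, and all critical points are smooth. Regularity of this kind is always unstable.

\begin{Th}\label{stable}
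If $h$ is definite, then for every smooth $2$-form uniformly close to $\omega$ all critical points are smooth in $D^+\cup I$. If $h$ is indefinite, then $\omega$ is a uniform limit of smooth $2$-forms, each of which has a weakly conformal critical point that is discontinuous at every point of $I$.
\end{Th}

The equivalence in Theorems \ref{main} and \ref{conv} concerns the estimate \eqref{est}. We do not claim that every Lagrangian without a preserved norm has a discontinuous critical point.

The proof of \eqref{est} uses neither Wente's inequality nor a change of gauge. We regard $\nabla u$ as the field generated by a measure and follow the flux of that measure from small scales to large ones. Where the measure is concentrated, the flux moves by the geodesic flow and its norm is conserved. The other scales produce summable errors.

Several ideas come from elsewhere. Convex functions along martingales go back to Burkholder \cite{Bur}, and our summation of errors was suggested by Glimm's interaction estimate \cite{Gli}. Geodesic necks are familiar for harmonic maps \cite{CT}. Up to replacing $\omega$ by $i\omega$, the form $h$ is the open string metric of \cite{SW}. The counter-examples adapt Frehse's $\log\log$ example \cite{Fre} and the use of logarithms of potentials to solve $-\Delta u=|\nabla u|^2$, see \cite{ADP}. Their model is the incomplete closed null geodesic of the Clifton--Pohl torus. For interior regularity with pseudo-Riemannian targets see \cite{Zhu}.

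Section 2 contains the proof of Theorem \ref{main}, and Section 3 those of Theorems \ref{Neg}, \ref{conv} and \ref{stable}.

\section{Proof of Theorem \ref{main}}
In this section all constants depend only on $N,K,\omega$ and $F$. We write $D(c,r)$ for a disc, and put $\varepsilon=\|\nabla u\|_{L^2}+\cE(u)\le1$ and $\mu_u=|\nabla u|^2dz$ on $D^+$.

\medskip
{\bf Step 1. A first order system.}
By density it is enough to test \eqref{NP} with $V=\varphi X(u)$, where $\varphi\in C_c^\infty(D(0,1))$ and $X$ is a vector field on $N$, tangent to $K$ unless $\varphi$ vanishes on $I$. We have:
\begin{equation}\label{var}
\delta\mathcal L(u)[\varphi X(u)]=\int_{D^+}J_X\cdot\nabla\varphi+Q_X\,\varphi,
\end{equation}
where
\begin{align*}
J_X&=\big(g(X,\partial_1u)+\omega(X,\partial_2u),\ g(X,\partial_2u)-\omega(X,\partial_1u)\big),\\
Q_X&=\tfrac12\textstyle\sum_j(\Lie_Xg)(\partial_ju,\partial_ju)+(\Lie_X\omega)(\partial_1u,\partial_2u).
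\end{align*}

Let $X_1,\dots,X_n$ be vector fields on $N$ which along $K$ are the projections onto $TK$ of the standard basis of $\R^n$. Choose finitely many functions $\chi_b$ that vanish on $K$ and whose differentials span the conormal space on $K$ and all of $T^*N$ elsewhere. For instance, take defining functions of $K$ together with their products with the coordinates. For $U\in T_yN\otimes\C$ set:
\[
\Lambda(y)U=\big(g(X_a,U)+i\omega(X_a,U),\ i\,d\chi_b(U)\big)_{a,b}\in\C^M .
\]
For $U\in T_yK\otimes\C$ this equals $((1-iB)U,0)$. Since $h$ is non-degenerate, $\Lambda(y)$ is injective for every $y\in N$. Let $\ell(y)$ be a smooth left inverse, and extend $\Lambda(y)$ to $\C^n$ by orthogonal projection.

Put $\Phi=\Lambda(u)(\partial_1u-i\partial_2u)$, so that $|\Phi|$ is comparable to $|\nabla u|$. The interior equation says that $\Delta u+f$ is a quadratic expression in $\nabla u$. Hence:
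\[
2\bar\partial\Phi=q(u)(\Phi,\Phi)-\Lambda(u)f\quad\mbox{in }D^+,
\]
where $q(y)$ is a real-bilinear map, smooth in $y$ and independent of $u$. The real part of the $a$-th equation is $\divop J_{X_a}=Q_{X_a}-f\cdot X_a$, and the real part of the $a$-th component of $q(u)(\Phi,\Phi)$ is $Q_{X_a}$. The $b$-components of the equation are purely imaginary.

Extend $\Phi$ by $\Phi(\bar z)=\overline{\Phi(z)}$. For a measure $T$ on the closed upper half-plane, let $T^*$ be the complex conjugate of its mirror image, and let $\cC[T]=\frac1{2\pi z}*(T+T^*)$. Then:
\[
2\bar\partial\Phi=S+S^*\quad\mbox{in }D(0,1),\qquad S=q(u)(\Phi,\Phi)\,dz|_{D^+}+\sigma,
\]
where $\sigma=-\Lambda(u)f\,dz-(f_0,0)\,dx_1|_I$ has mass $\|\sigma\|\lesssim\cE(u)$. For test functions even in $x_2$, this follows from \eqref{var} and from the identity $\int_{D^+} d(\chi_b(u))\wedge d\varphi=0$, which holds because $\chi_b(u)$ has zero trace. Odd test functions vanish on $I$, and for them it follows from the interior equation by a cut-off. Consequently:
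\begin{equation}\label{cauchy}
\Phi=\cC[S]+\Phi_{\rm hol},\qquad|\Phi_{\rm hol}|\lesssim\varepsilon\quad\mbox{in }D(0,1/2),
\end{equation}
because $\Phi_{\rm hol}$ is holomorphic in $D(0,1)$ with $L^1$ norm $O(\varepsilon)$.

\medskip
{\bf Step 2. Point sources and geodesics.}
We treat interior and boundary sources together, with the following notation:
\[
\begin{array}{l|ccccc}
\mbox{type}&Y&\mbox{norm }F&\Theta&\Pi&\cP_yv\quad(v\in T_yY)\\ \hline
\mbox{interior}&(N,g)&|\cdot|&2\pi&{\rm id}&2\pi\Lambda(y)v\\
\mbox{boundary}&(K,h)&F&\pi&\re&\pi\Lambda(y)(1+iB)v=\pi((1+B^2)v,0)
\end{array}
\]
In both cases put $\cQ_y(v)=\Theta^{-2}\,\Pi\int_0^\Theta q(y)(e^{-i\theta}\cP_yv,e^{-i\theta}\cP_yv)\,d\theta$. We claim that along every geodesic $\gamma$ of $Y$:
\begin{equation}\label{ode}
\frac d{dt}\,\cP_\gamma\gamma'=\cQ_\gamma(\gamma').
\end{equation}
In the interior case this is the equation for $\Phi$ when $u=\gamma(\log|z|)$, a map which solves the interior equation with $f=0$.

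In the boundary case, with $z=e^{t+i\theta}$, the field $\cP_yv/(\pi z)$ corresponds to $(\partial_tu,\partial_\theta u)=(v,-Bv)$. Observe that:
\[
\tfrac12h(v,v)=\min_{w\in T_yK}\big(\tfrac12|v|^2+\tfrac12|w|^2+\omega(v,w)\big),
\]
with the minimum at $w=-Bv$. Let $X$ be tangent to $K$, and differentiate this identity along the flow of $X$. In the coordinates $(t,\theta)$ we obtain the first of the following formulas; the second is immediate:
\begin{equation}\label{env}
Q_X=\tfrac12(\Lie_Xh)(v,v),\quad J_X=(h(v,X),0)\qquad\mbox{if }(\partial_tu,\partial_\theta u)=(v,-Bv).
\end{equation}
Thus \eqref{ode} is the geodesic equation in the form $\frac d{dt}h(\gamma',X_a)=\frac12(\Lie_{X_a}h)(\gamma',\gamma')$.

We need $F$ to be Lipschitz. The next lemma gives this, and will be used again in Section 3. We denote the geodesic flow of $h$ by $\phi_t$.

\begin{Lem}\label{lip}
Let $F\colon TK\to[0,\infty)$ be Borel, sublinear on each fibre, comparable to $|\cdot|$, and non-increasing along $\phi_t$. Then $F$ is invariant and locally Lipschitz.
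\end{Lem}
{\bf Proof.} Forward orbits satisfy $|\phi_tv|\lesssim|v|$. Reversing geodesics, we see that the flow is complete and that $|\phi_tv|$ is comparable to $|v|$ for all $t$.

Work in a bounded invariant set and fix a small $T>0$. If $v'$ is close to $v$, the inverse function theorem gives $\tilde v$ in the fibre of $v$ such that $\phi_T\tilde v$ lies in the fibre of $\phi_Tv'$, with $|\tilde v-v|+|\phi_T\tilde v-\phi_Tv'|\le C\dist(v,v')$. Since $F$ is uniformly Lipschitz on the fibres:
\begin{equation}\label{oneside}
F(\phi_Tv')\le F(v)+C\dist(v,v').
\end{equation}
The sets $\{F\le a\}$ have finite Liouville measure and are mapped into themselves by $\phi_t$ for $t>0$. So $F$ is constant on almost every orbit. Given $v$, choose $v_j\to v$ on such orbits. Using \eqref{oneside} twice:
\[
F(v)\le F(\phi_{-T}v_j)+o(1)=F(\phi_{2T}v_j)+o(1)\le F(\phi_Tv)+o(1).
\]
Hence $F$ is invariant, and \eqref{oneside} is then a Lipschitz bound.\hfill$\Box$

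\medskip
For each of the two types, for $y\in Y$ and $P\in\Pi\C^M$, write $P=\cP_yv+P^\perp$ with $P^\perp$ orthogonal to the real subspace $\cP_y(T_yY)$. Set:
\[
G(y,P)=F(v)+|P^\perp|.
\]
Near $Y$ put $G(y,\cdot)=G(\pi_Yy,\cdot)$, where $\pi_Y$ is the nearest point projection. Extend $G$ to all $y\in\R^n$ by interpolating with $|P|$. Each $G(y,\cdot)$ is then a norm comparable to $|\cdot|$, and:
\begin{equation}\label{Glip}
|G(y,P)-G(y',P)|\lesssim|y-y'|\,|P|.
\end{equation}

\medskip
{\bf Step 3. Reduction to a halving property.}
Let $\Omega=D^+_{1/2}$, and let $\mu$ be a finite positive measure on the closed upper half-plane. We say that a function is \emph{dominated by $\mu$} if its modulus is at most $\int k(z,\zeta)\,d\mu(\zeta)$ for a.e.\ $z\in\Omega$, for some Borel kernel $k\ge0$ with:
\begin{equation}\label{ker}
\|k(\cdot,\zeta)\|_{L^4(\Omega\setminus D(\zeta,s))}\le s^{-1/2}\qquad\mbox{for all }\zeta\mbox{ and all }s>0.
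\end{equation}
Domination is preserved when $\mu$ is increased, and a sum of functions is dominated by the sum of the measures: take convex combinations of the kernels. The function $\cC[T]$ is dominated by $C|T|$. A function $\Psi\in L^4(\Omega)$ is dominated by $C\|\Psi\|_{L^4}\delta_i$, where $\delta_i$ is the Dirac mass at $z=i$. H\"older's inequality on dyadic annuli gives:
\begin{equation}\label{size}
r^{-1/3}\|k(\cdot,\zeta)\|_{L^{3/2}(\Omega\cap D(c,r))}\lesssim\min\big(1,(r/|\zeta-c|)^{1/2}\big).
\end{equation}

\begin{Prop}\label{half}
There are constants $\rho,\eta_0>0$ and $C_0\ge L\ge1$ with the following property. If $\Phi$ is dominated by $\mu\ge L|\sigma|$ and $\eta:=\|\mu\|+\varepsilon\le\eta_0$, then $\Phi$ is dominated by $\frac12\mu+\mu_0$, where
\[
\mu_0=C_0\big(|\sigma|+\mu_u|_{\{|z|\ge\rho\}}+\varepsilon\delta_i\big).
\]
\end{Prop}

Let us deduce the theorem. We may enlarge $C_0$, so by \eqref{cauchy} the function $\Phi$ is dominated by $C\mu_u+\mu_0$. If $\varepsilon$ is small we can iterate the proposition, and $\Phi$ is dominated by $2^{-j}C\mu_u+2\mu_0$ for every $j$. Applying \eqref{size} with $c=0$ and letting $j\to\infty$ gives \eqref{est} for $r\le1/2$. For larger $r$ the estimate is trivial.

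If $u$ is a critical point, rescale around any point of $I$ so that $\varepsilon$ is small. Now $\sigma=0$. On $D^+_{\rho/2}$, the function $|\Phi|$ is bounded by the sum of a sequence tending to zero in $L^1$ and a sequence bounded in $L^4$. Hence $\Phi\in L^4$ near $0$. It follows in turn that $\bar\partial\Phi\in L^2$, that $\Phi\in W^{1,p}$ for all $p<\infty$, and that $u\in C^{1,\alpha}$ near $0$. Schauder theory for $2\bar\partial\Phi=q(u)(\Phi,\Phi)$, with $\im\Phi=0$ on $I$, gives smoothness up to $I$.

It remains to prove Proposition \ref{half}. From now on all subsets of the plane are intersected with the closed upper half-plane.

\medskip
{\bf Step 4. A tree of rectangles.}
Let $\lambda$ be the sum of $\mu+\mu_u$, of its mirror image, and of $\varepsilon\delta_i$. Put:
\[
\psi(s)=\min(s,1/s)^{1/12},\qquad d(c,r)=\int_\C\psi(|\zeta-c|/r)\,d\lambda(\zeta).
\]
For a closed rectangle $R$ let $r_R=\frac1{20}\operatorname{diam}R$. We say that $R$ is of boundary type if one of its sides lies on the real axis, and of interior type otherwise. Let $\partial'R$ be the union of the sides that do not lie on the axis. Let $c_R$ minimize $d(\cdot,r_R)$ over $R\cap\R$ in the boundary case, and over $R$ in the interior case.

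We start from $R_0=[-a,a]\times[0,a]$. By averaging over $a\in[10^{-3},2\cdot10^{-3}]$ we arrange that $\int\log^+(1/\dist(\zeta,\partial'R_0))\,d\mu\lesssim\eta$.

Each rectangle $R$ is split into two children by a segment $s_R$, perpendicular to a longest side and meeting it in its middle third. We require:
\begin{equation}\label{cut}
\dist(c_R,s_R)\ge r_R,\qquad\int\log^+\frac{r_R}{2\dist(\zeta,s_R)}\,d\mu(\zeta)\lesssim d(c_R,r_R).
\end{equation}
The middle third has length at least $4r_R$, so the first condition leaves a set of positions of length at least $2r_R$. For these positions only points with $r_R/2\le|\zeta-c_R|\le21r_R$ contribute to the integral, and the second condition follows by averaging. In particular $\mu(s_R)=0$.

All the rectangles have ratio of sides at most $3$. A child $R'$ of $R$ has $r_{R'}/r_R\in[1/3,7/8]$. A rectangle of interior type is at distance at least $4r_R$ from the axis. Define:
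\[
d_R=d(c_R,r_R)+\mu\{\zeta:\dist(\zeta,\partial'R)\le r_R/4\}.
\]
For every chain $R_0\supset R_1\supset\cdots$ of successive children we have:
\begin{equation}\label{chain}
\textstyle\sum_jd_{R_j}\lesssim\eta .
\end{equation}
Indeed, $\sum_jd(c,r_{R_j})\lesssim\|\lambda\|\lesssim\eta$ for each fixed $c$. A finite chain consists of a boundary part followed by an interior part. On each part we compare $c_{R_j}$ with the point $c_R$ of its last rectangle, and obtain $\sum_jd(c_{R_j},r_{R_j})\lesssim\eta$. Next, $\partial'R_j$ lies in $\partial'R_0\cup\bigcup_{l<j}s_{R_l}$. The number of $j>l$ with $\dist(\zeta,s_{R_l})\le r_{R_j}/4$ is bounded by a multiple of the logarithm in \eqref{cut} for $R_l$, and similarly for $\partial'R_0$. Integrating in $\zeta$ and summing in $l$ proves \eqref{chain}.

\medskip
{\bf Step 5. The flux of a rectangle.}
Let $k$ be a kernel through which $\mu$ dominates $\Phi$. On $\Omega$ put $\Phi_\zeta=k(\cdot,\zeta)\Phi/\int k(\cdot,\zeta')\,d\mu(\zeta')$, with $0/0=0$. Then:
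\[
|\Phi_\zeta|\le k(\cdot,\zeta),\qquad\int\Phi_\zeta\,d\mu=\Phi,\qquad\int|\Phi_\zeta|\,d\mu=|\Phi|.
\]
We assign to the point $\zeta$ the following part of $S$:
\[
S_\zeta=q(u)(\Phi,\Phi_\zeta)\,dz|_\Omega+\frac{d\sigma}{d\mu}(\zeta)\,\delta_\zeta .
\]
Let $y(\zeta,r)$ be the mean of $u$ on $\{r/2<|z-\zeta|<r\}$. We discard the rectangles with $\mu(R)=0$. For the others we set:
\[
P_R=\Pi_R\int_RS_\zeta(D(\zeta,r_R))\,d\mu(\zeta),\qquad y_R=\frac1{\mu(R)}\int_Ry(\zeta,r_R)\,d\mu(\zeta),
\]
where $\Pi_R$, and $G_R$ below, are those of the type of $R$. The main inequality is the following one, in which $R'$ runs over the children of $R$:
\begin{equation}\label{key}
G_R(y_R,P_R)\le\sum_{R'}G_R(y_{R'},\Pi_RP_{R'})+Cd_R\Big(\mu(R)+\sum_{R'}|P_{R'}|\Big).
\end{equation}

To prove it, translate and rescale so that $c_R=0$ and $r_R=1$. The functions $\Phi$ and $k$ scale like gradients, and masses are unchanged. We drop the index $R$ from $G$, $\Pi$ and $d$. Put:
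\[
Z=D(0,1/8),\qquad m=\mu(Z),\qquad W=\|\Phi\|_{L^{3/2}(D(0,100))}.
\]
By \eqref{size} we have $W\lesssim m+d$. For $\zeta\in R'$ let $A(\zeta)=\{r_{R'}\le|z-\zeta|<1\}$. Then:
\begin{equation}\label{incr}
P_R-\sum_{R'}\Pi P_{R'}=\Pi\int_R\int_{A(\zeta)}q(u)(\Phi,\Phi_\zeta)\,dz\,d\mu(\zeta).
\end{equation}
This is $O(W\mu(R))$ by \eqref{ker}, and $|y_R-y_{R'}|\lesssim W$ by Poincar\'e's inequality. If $m\le d$, then \eqref{key} follows from \eqref{Glip} and the triangle inequality.

Assume therefore that $m>d$. The definition of $d_R$ forces $\dist(0,\partial'R)>1/8$. So $Z$ lies in one child $R_*$, which has the same type as $R$. We write $r_*=r_{R_*}$ and $s=\log(1/r_*)$, and call the other child $R''$. We have:
\[
W\lesssim m\le\mu(R_*),\qquad\mu(R\setminus Z)\lesssim d,\qquad|P_{R''}|\lesssim d.
\]
The last bound holds because $P_{R''}$ involves only $\mu_u$ and $|\sigma|\le\mu$ on $\{1/8\le|z|\le21\}$.

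\medskip
{\bf Estimate of $\Phi$ on the annulus.}
Let $A=\{1/6<|z|<1\}$, an annular sector of angle $\Theta$, and let $P=\Pi S(D(0,1))$. The $L^{3/2}(A)$ norm of $(z-\zeta)^{-1}-\mathbf 1_{|\zeta|<1}\,z^{-1}$ is $O(\psi(|\zeta|))$, and $|S|+|S^*|\lesssim\lambda$. The term $\Phi_{\rm hol}$ is controlled by the atom $\varepsilon\delta_i$ of $\lambda$. Hence \eqref{cauchy} gives:
\[
\|\Phi-P/(\Theta z)\|_{L^{3/2}(A)}\lesssim d.
\]
Let $y_*=y(0,r_*)$. Since $\|\nabla u\|^2_{L^2(A)}\lesssim d\lesssim\eta$, the Poincar\'e and trace inequalities show that $y=\pi_Yy_*$ is defined, and that:
\[
|y_*-y|+\|u-y\|_{L^6(A)}\lesssim d^{1/2}.
\]
So we may replace $\Lambda(u)$ and $\ell(u)$ by $\Lambda(y)$ and $\ell(y)$, with errors $O(d)$ in $L^{3/2}(A)$. With $U=\ell(y)P/\Theta$ we get:
\[
\|\partial_tu-i\partial_\theta u-U\|_{L^{3/2}(A)}\lesssim d,\qquad P=\Theta\Lambda(y)U+O(d).
\]
In the interior case $\partial_\theta u$ has mean zero, so $\im U=O(d)$. In the boundary case $P$ is real and its $b$-components vanish, so $U=(1+iB)v_0+O(d)$ for some $v_0\in T_yK$. In both cases there is $v_0\in T_yY$ with $P=\cP_yv_0+O(d)$ and $\re U=v_0+O(d)$.

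\medskip
{\bf Estimate of $P_{R_*}$.}
We have $P_{R_*}=P+O(d)$. Indeed, the contributions to the difference from $\sigma$ and from the region $|z|\ge1/16$ are bounded by a multiple of $\lambda\{1/16\le|z|\le21\}\lesssim d$. In the region $|z|<1/16$ only the points $\zeta\notin Z$ contribute to the difference. By \eqref{ker} they give at most $CW\int_{\zeta\notin Z}|\zeta|^{-1/2}d\mu\lesssim d$.

Decompose $P_{R_*}=\cP_yv+P^\perp$ as in Step 2, and put $\Psi=\cP_yv/(\Theta z)$. Then $v=v_0+O(d)$, and therefore:
\begin{equation}\label{approx}
|P^\perp|+\|\Phi-\Psi\|_{L^{3/2}(A)}+\|\partial_tu-v\|_{L^{3/2}(A)}\lesssim d,\qquad|v|\lesssim\min(m,d^{1/2}).
\end{equation}
The bound on $v$ follows from the same bound on $\|\Phi\|_{L^{3/2}(A)}$.

\medskip
{\bf Estimate of the positions.}
Let $y_1=y(0,1)$. Moving the centre of an annulus to $\zeta$ changes it by a set of area $O(|\zeta|)$. By the embedding $W^{1,3/2}\subset L^6$, we have $|y(\zeta,r)-y(0,r)|\lesssim W|\zeta|^{5/6}$ for $\zeta\in R$ and $r\in\{r_*,1\}$. Averaging with respect to $\mu$ gives:
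\begin{equation}\label{pos}
|y_R-y_1|+|y_{R_*}-y_*|\lesssim d.
\end{equation}
By \eqref{approx}, $y_1=y_*+sv+O(d)$. Let $\gamma$ be the geodesic of $Y$ with $\gamma(0)=y$ and $\gamma'(0)=v$. Since $|v|^2+|v||y_*-y|\lesssim d$, we obtain:
\begin{equation}\label{pos2}
\pi_Yy_1=\gamma(s)+O(d).
\end{equation}

\medskip
{\bf Estimate of the increment \eqref{incr}.}
The points $\zeta\in R\setminus Z$ contribute $O(md)$. For $\zeta\in Z$ we replace $A(\zeta)$ by $A(0)$. By H\"older's inequality with $\frac23+\frac14+\frac1{12}=1$, this costs at most $CW\int_Z|\zeta|^{1/12}d\mu\lesssim md$.

We are left with $\Pi\int_{A(0)}q(u)(\Phi,\Phi^Z)$, where $\Phi^Z=\int_Z\Phi_\zeta\,d\mu$. By \eqref{ker} and \eqref{size}, $\|\Phi^Z\|_{L^4(A(0))}\lesssim m$ and $\|\Phi-\Phi^Z\|_{L^{3/2}(A(0))}\lesssim d$. The difference $q(u)(\Phi,\Phi^Z)-q(y)(\Psi,\Psi)$ equals:
\[
q(u)(\Phi-\Psi,\Phi^Z)+q(u)(\Psi,\Phi^Z-\Psi)+(q(u)-q(y))(\Psi,\Psi).
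\]
The integrals of these terms are $O(dm)$, $O(|v|d)$ and $O(d^{1/2}|v|^2)$, and all three are $O(md)$. So \eqref{incr} equals $s\cQ_y(v)+O(md)$. By \eqref{ode}, $\cP_yv+s\cQ_y(v)=\cP_{\gamma(s)}\gamma'(s)+O(|v|^3)$. Hence:
\[
P_R=\cP_{\gamma(s)}\gamma'(s)+P^\perp+\Pi P_{R''}+O(md).
\]

We now use the hypothesis $F(\gamma'(s))=F(v)$. We have $|P^\perp|+|P_{R''}|\lesssim d$, and the points $y_1,y_*,y_{R''}$ are within $O(m)$ of each other. So \eqref{Glip} and \eqref{pos2} give:
\[
G(y_1,P_R)\le F(v)+|P^\perp|+G(y_{R''},\Pi P_{R''})+Cmd .
\]
Since $F(v)+|P^\perp|=G(y_*,P_{R_*})$, the inequality \eqref{key} follows from \eqref{pos}.

\medskip
{\bf Step 6. Proof of Proposition \ref{half}.}
We iterate \eqref{key} from $R$ down to its descendants of generation $j$. Along a chain the type changes at most once, which costs a fixed factor. The product of the factors $1+Cd_{R'}$ is bounded by \eqref{chain}. Also by \eqref{chain}, the sum of $d_{R'}\mu(R')$ over $R$ and all its descendants is $O(\eta\mu(R))$. Thus:
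\[
|P_R|\lesssim\eta\,\mu(R)+\sum_{R'\subset R\text{ of generation }j}|P_{R'}|.
\]
Since $\iint|\Phi||\Phi_\zeta|\,dz\,d\mu<\infty$, dominated convergence shows that the last sum is at most $|\sigma|(R)+o(1)$ as $j\to\infty$. With $\kappa=\eta+1/L$, and constants independent of $L$, we conclude that:
\begin{equation}\label{flux}
|P_R|\lesssim\kappa\,\mu(R).
\end{equation}

Let $\beta_R=|R|^{-1}\mathbf 1_R\,dz$, and set:
\[
\cM_R=\int_RS_\zeta|_{D(\zeta,r_R)}\,d\mu(\zeta)-P_R\beta_R,\qquad T_R=\cM_R-\sum_{R'}\cM_{R'}.
\]
The total masses of $\cM_R$ and $T_R$ are annihilated by $\Pi_R$. Hence $\cM_R+\cM_R^*$, tested with a smooth $\varphi$, gives $O(r_R\|\nabla\varphi\|_\infty\|\cM_R\|)$. The sum of $\|\cM_R\|$ over one generation is $O(\|\mu_u\|+\|\sigma\|)$. It follows that $\cC[\cM_{R_0}]=\sum_R\cC[T_R]$ in the sense of distributions.

The Dirac masses cancel in $T_R$. By \eqref{ker} and \eqref{flux}, $\|T_R\|_{L^{4/3}}\lesssim\kappa\mu(R)r_R^{-1/2}$. The Hardy--Littlewood--Sobolev inequality and the vanishing of the mass give, for $\zeta\in R$:
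\[
\|\cC[T_R]\|_{L^4}\lesssim\frac{\kappa\mu(R)}{r_R^{1/2}},\qquad|\cC[T_R](z)|\lesssim\frac{\kappa\mu(R)\,r_R}{|z-\zeta|^2}\quad\mbox{for }z\in\Omega\setminus D(\zeta,100r_R).
\]
Consider the kernel $k'(z,\zeta)=\sum_{R\ni\zeta}|\cC[T_R](z)|/\mu(R)$, which we set equal to zero when $\zeta$ lies on a cut. Its norm in $L^4(\Omega\setminus D(\zeta,s))$ is at most:
\[
C\kappa\Big(\sum_{R\ni\zeta,\ 100r_R\ge s}r_R^{-1/2}+\sum_{R\ni\zeta,\ 100r_R<s}r_R\,s^{-3/2}\Big)\lesssim\kappa\,s^{-1/2}.
\]
So $\cC[\cM_{R_0}]$ is dominated by $C\kappa\mu$, and by \eqref{flux} so is $\cC[P_{R_0}\beta_{R_0}]$. Put $S'=\cM_{R_0}+P_{R_0}\beta_{R_0}$. For $L$ large and $\eta_0$ small, $\cC[S']$ is dominated by $\mu/2$.

The remainder $S-S'$ has three parts. The first is $\int S_\zeta|_{\Omega\setminus D(\zeta,r_{R_0})}\,d\mu$. Its $L^{4/3}$ norm is $O(\varepsilon)$, so its transform is dominated by $C\varepsilon\delta_i$, as is $\Phi_{\rm hol}$. The other two are $\int_{\zeta\notin R_0}S_\zeta|_{D(\zeta,r_{R_0})}\,d\mu$ and $q(u)(\Phi,\Phi)\,dz|_{D^+\setminus\Omega}$. They are bounded by $C\mu_u+|\sigma|$ and supported in $\{|z|\ge\rho\}$, with $\rho=10^{-3}/2$. Thus $\Phi-\cC[S']$ is dominated by $\mu_0$ if $C_0$ is large. This proves the proposition and the theorem.\hfill$\Box$

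\section{Proof of Theorems \ref{Neg}, \ref{conv} and \ref{stable}}
We first construct the discontinuous critical points, and then show that \eqref{est} produces a preserved norm.

\subsection{A family of singular solutions}
\begin{Lem}\label{sing}
Let $\Gamma\colon\{|\im w|\le\delta\}/p\mathbb Z\to K$, with $p>0$, be a smooth conformal embedding that solves the interior equation in \eqref{NP} with $f=0$. Suppose that at every point $w$:
\begin{equation}\label{reeb}
B\,d\Gamma(e^{-i\im w})=-d\Gamma(ie^{-i\im w}).
\end{equation}
Then $\mathcal L$ has a weakly conformal critical point that is discontinuous at every point of $I$.
\end{Lem}
{\bf Proof.} Let $(\xi_j)_{j\ge1}$ be dense in $I$ and let $L>\pi/\delta$. For $1\le l\le\infty$ put:
\[
w_l(z)=\log\Big(L+\sum_{j=1}^{l}4^{-j}\log\frac2{z-\xi_j}\Big),\qquad u_l=\Gamma\circ w_l .
\]
On $D^+$ the sum has positive real part, and its imaginary part is at most $\pi$ in modulus. So $w_l$ is holomorphic and $|\im w_l|<\delta$. By conformal invariance, $u_l$ is weakly conformal and solves the interior equation. Moreover:
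\[
|w_l'(z)|\le\sum_{j\ge1}\frac{4^{-j}}{|z-\xi_j|\,\big(L+4^{-j}\log(2/|z-\xi_j|)\big)} .
\]
The $j$-th term has $L^2(D^+)$ norm at most $2^{-j}(\pi/L)^{1/2}$. By dominated convergence, $u_l\to u_\infty$ in $W^{1,2}$.

Let $l$ be finite. On $I\setminus\{\xi_1,\dots,\xi_l\}$ the derivative of $e^{w_l}$ is real, so $w_l'$ is a real multiple of $e^{-i\im w_l}$. By \eqref{reeb} we have $\partial_2u_l=-B\,\partial_1u_l$ there, which is the boundary condition. Points have zero capacity, so logarithmic cut-offs in \eqref{var} show that $u_l$ is a critical point. Passing to the limit in \eqref{var}, so is $u_\infty$.

As $z$ tends vertically to $\xi_j$, we have $\re w_\infty\to+\infty$ and $\im w_\infty\to0$. So $u_\infty$ accumulates on the whole closed curve $\Gamma(\R)$. Since the $\xi_j$ are dense, $u_\infty$ has no limit at any point of $I$.\hfill$\Box$

\subsection{Counter-Examples to Continuity}
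{\bf Proof of Theorem \ref{Neg}.} We have $\divop b=0$, so $H=0$. Also $Bv=b\times v$, so the eigenvalues of $h$ are $1$, $1-|b|^2$, $1-|b|^2$. With $a=\cos y_2\sin y_3$ one computes:
\[
|b+e_3|^2=9(1+2a+2a^2)\ge9/2 .
\]
Hence $|b|\ge3/\sqrt2-1>1$, and the problem is elliptic.

Take $\Gamma(w)=(\re w,\im w,0)$ and $e=d\Gamma(e^{-i\im w})=(\cos y_2,-\sin y_2,0)$. On $\{y_3=0\}$ we have $b=3e-e_3$, so $Be=-e_3\times e$. This is \eqref{reeb}, and Lemma \ref{sing} applies.\hfill$\Box$

\medskip
{\bf Proof of Theorem \ref{stable}.} Definiteness is an open condition in the uniform topology, so the first assertion follows from Theorem \ref{main}. Let $h$ be indefinite and let $\delta>0$ be small. The negative eigenspaces of $1+B^2$ have even dimension, so $\dim K\ge3$.

\medskip
{\bf Step 1.} The null geodesics of $h$, reparametrized by $g$-arclength, define a flow on the non-empty compact set $\{v\in TK:|v|=|Bv|=1\}$. There are therefore orbit segments of length at least $1$ whose endpoints are arbitrarily close in $TK$. We close such a segment by a $C^1$-small modification, and make it embedded by a further small perturbation. This gives a smooth embedded closed curve $\alpha$ in $K$ with $|\alpha'|=1$ and $\big||B\alpha'|-1\big|<\delta$.

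Since $B\alpha'\perp\alpha'$, there is an embedded annulus $\Sigma\subset K$ containing $\alpha$ whose oriented tangent plane along $\alpha$ is spanned by $(\alpha',-B\alpha')$. We give $\Sigma$ the complex structure induced by $g$, and approximate $\alpha$ in $C^1$ by a real analytic curve of $\Sigma$. Its parametrization extends to an orientation preserving conformal embedding $\Gamma$ of a thin periodic strip into $\Sigma$.

\medskip
{\bf Step 2.} Let $e$ and $e'$ be the unit vectors in the directions of $d\Gamma(e^{-i\im w})$ and $d\Gamma(ie^{-i\im w})$. The vector $V=Be+e'$ is tangent to $K$ and orthogonal to $e$. It is $O(\delta)$ if the strip is thin enough. Extend the $2$-form $-e^\flat\wedge V^\flat$ from the image of $\Gamma$ to a smooth form on $N$ of size $O(\delta)$, and add it to $\omega$. The resulting form $\omega_1$ has $\omega_1(e,X)=-g(e',X)$ for $X\in TK$, so it satisfies \eqref{reeb}.

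\medskip
{\bf Step 3.} Let $f$ be the left-hand side of the interior equation for $\Gamma$ and $\omega_1$. It is normal to $\Sigma$, because $\Gamma$ is conformal. Let $\varpi$ be a $2$-form on $N$ with $\varpi(\partial_1\Gamma,\partial_2\Gamma)=1$. Let $\chi$ be a function that vanishes on the image of $\Gamma$ and has gradient $-f$ there. By cutting off in the normal directions we can make $\chi\varpi$ uniformly smaller than $\delta$. Along $\Gamma$ this form vanishes, and:
\[
d(\chi\varpi)(X,\partial_1\Gamma,\partial_2\Gamma)=-g(f,X).
\]
So $\omega_1+\chi\varpi$ is within $O(\delta)$ of $\omega$ and satisfies all the hypotheses of Lemma \ref{sing}.\hfill$\Box$

\subsection{Construction of a Preserved Norm}
We prove Theorem \ref{conv}. The norm will be the least amount of $L^1$ forcing needed to create a given flux.

Let $E_y\colon T_yN\to N$ be the exponential map of an auxiliary metric for which $K$ is totally geodesic. For small $v\in T_yK$ and $z=e^{t+i\theta}$ put:
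\[
u_v(z)=E_y(tv-\theta Bv)=E_y\big(\re((1+iB)v\log z)\big).
\]
A \emph{filling} of $v$ is a smooth admissible map on $\overline{D^+}$ that equals $u_v$ for $|z|\ge1/2$. Define:
\begin{align*}
c_\delta(v)&=\inf\big\{\cE(u):u\mbox{ is a filling of }v,\ \|\nabla u\|_{L^2}^2\le\delta\big\},\\
F_0(v)&=\sup_{\delta>0}\ \limsup_{m\downarrow0,\ v'\to v}\frac{c_\delta(mv')}m ,
\end{align*}
where $v'\to v$ in $TK$. The function $F_0$ is positively homogeneous. It is Borel, being a monotone limit of upper semicontinuous functions. Cutting off $tv-\theta Bv$ in $\{1/4<|z|<1/2\}$ shows that $F_0(v)\le C|v|$.

Both $\cE$ and the energy are invariant under conformal changes of variable. We shall also use the following remark. Two admissible maps on a fixed half-annulus that are $C^2$-close to a constant, and within $\beta$ of each other in $C^2$, can be joined by a cut-off in a chart $E_y$. This changes $\cE$ and the energy by $O(\beta)$.

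\medskip
{\bf Step 1. $F_0$ is subadditive.} Let $v_1,v_2$ lie in the same fibre. A vector $v'\in T_yK$ close to $v_1+v_2$ can be written as $v_1'+v_2'$ with $v_j'$ close to $v_j$. Fix a small $\kappa>0$. On $D^+$, with the half-discs of radius $\kappa^2$ centred at $\pm\kappa$ removed, consider:
\[
u(z)=E_y\Big(m\re\big[(1+iB)\big(v_1'\log(z-\kappa)+v_2'\log(z+\kappa)\big)\big]\Big).
\]
The argument of $E_y$ solves the linear problem with coefficients frozen at $y$. So the energy and $\cE$ of this piece are $O_\kappa(m^2)$.

For $|z|\ge1/4$ the map $u$ is within $O(\kappa m)$ of $u_{mv'}$ in $C^2$. Rescale the two holes to unit size. On $\{1\le|z|\le2\}$, the map is then within $O(\kappa m)+O_\kappa(m^2)$ of $u_{mv_j''}$, where $v_j''\in TK$ is at distance $O_\kappa(m)$ from $v_j'$. We insert fillings of $mv_1''$ and $mv_2''$ with energy at most $\delta/3$ and join the pieces. This gives $F_0(v_1+v_2)\le F_0(v_1)+F_0(v_2)+O(\kappa)$, and we let $\kappa\to0$.

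\medskip
{\bf Step 2. $F_0$ is non-increasing along the flow.} Let $\gamma\colon[0,s_0]\to K$ be an $h$-geodesic. On the strip $0\le t\le s_0/m$, $0\le\theta\le\pi$, with $s=mt$, consider:
\[
u(t,\theta)=E_{\gamma(s)}\big(-m\theta B\gamma'(s)+m^2\xi(s,\theta)\big),
\]
where $\xi(s,\theta)\in T_{\gamma(s)}N$ is tangent to $K$ at $\theta=0,\pi$. We have $(\partial_tu,\partial_\theta u)=m(\gamma',-B\gamma')+O(m^2)$, and the second derivatives are $O(m^2)$. All the expansions are smooth in $(s,\theta,m)$.

For $\xi=0$, the left-hand sides of \eqref{NP} on the strip are therefore $m^2\hat f+O(m^3)$ and $m^2\hat f_0+O(m^3)$, with $\hat f$ and $\hat f_0$ independent of $m$. For $X$ tangent to $K$ we have $\divop J_X=Q_X-f\cdot X$ in the strip and $J_X\cdot\nu=f_0\cdot X$ on its two sides. Integrating in $\theta$ and using \eqref{env}, we find:
\[
\int_0^\pi\hat f\cdot X\,d\theta+\sum_{\theta=0,\pi}\hat f_0\cdot X=\pi\Big(\frac12(\Lie_Xh)(\gamma',\gamma')-\frac d{ds}h(\gamma',X)\Big)=0 .
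\]
This is the compatibility condition for the problem:
\[
\partial_\theta^2\xi=\hat f\quad\mbox{in }(0,\pi),\qquad\xi\in TK\quad\mbox{and}\quad(\partial_\nu\xi)^{TK}=-\hat f_0\quad\mbox{at }\theta=0,\pi .
\]
We take the solution whose tangential part has mean zero. With this $\xi$ both left-hand sides of \eqref{NP} are $O(m^3)$. Since the strip has length $s_0/m$, the map has $\cE(u)=O(m^2)$ and energy $O(m)$.

On pieces of bounded length at the two ends, $u$ is within $O(m^2)$ in $C^2$ of $u_{m\gamma'(0)}$ and of a translate in $t$ of $u_{m\gamma'(s_0)}$. We attach a filling of $m\gamma'(0)$ at the inner end, adjust the outer end, and rescale by $r=e^{-s_0/m}$. The result is a filling of $m\gamma'(s_0)$. For small $m$, and uniformly for nearby geodesics, we get:
\[
c_{2\delta}(m\gamma'(s_0))\le c_\delta(m\gamma'(0))+O(m^2).
\]
Hence $F_0(\gamma'(s_0))\le F_0(\gamma'(0))$.

\medskip
{\bf Step 3. Conclusion.} Given $v\in TK$, carry out Step 2 with $\gamma'(0)=v$, a small $s_0>0$, and an almost optimal filling of $mv$. The resulting map equals $u_{mv}(z/r)$ for $r/2\le|z|\le r$. If $\delta$ and $m$ are small, \eqref{est} applies to it and gives:
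\[
m|v|\le C\big(e^{-s_0/(2m)}+c_\delta(mv)\big)+O(m^2).
\]
Dividing by $m$ and letting $m\to0$, we obtain $|v|\le CF_0(v)$.

Thus $F_0$ satisfies the hypotheses of Lemma \ref{lip}, and so it is continuous and invariant. Since $\phi_t(-v)=-\phi_{-t}v$, the function $F(v)=F_0(v)+F_0(-v)$ is a preserved norm.\hfill$\Box$

\end{document}
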